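\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf{C}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\BT}{\mathrm{BT}}
\newcommand{\AS}{\mathrm{AS}}
\newcommand{\ii}{\mathrm{i}}

\begin{document}
\title{The stable model of the Lubin--Tate curve $\X(\pi^n)$\\ as an explicit blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
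Tsushima computed the stable reduction of the Drinfeld modular curve $X(\pi^2)$, with its intersection multiplicities, by a sequence of blow-ups. For odd residue characteristic, Weinstein found the components of the stable reduction at every level, but not the multiplicities. In this paper we construct the stable model itself. For every non-archimedean local field and every $n$, it is the normalized blow-up of Drinfeld's model along an explicit ideal, built from a truncated Hodge--Tate period and the roots of polynomials of degree at most four. We compute the widths of all annuli, for an arbitrary level subgroup, and we construct the stable models of the Drinfeld coverings as well. The proofs are local and use no representation theory.
\end{abstract}

\section{Introduction}
Let $F$ be a non-archimedean local field with ring of integers $\OO$, uniformizer $\pi$ and residue field $k=\mathbb{F}_q$ of characteristic $p$. We make no assumption on $p$ or on the characteristic of $F$. Let $A_n$ $(n\ge1)$ be the deformation ring, with Drinfeld level $\pi^n$, of the one-dimensional formal $\OO$-module of height $2$ over $\bar k$. It is an algebra over the integers of the $n$-th Lubin--Tate extension $F_n$ of $\hat F^{\rm ur}$. We write $\X(\pi^n)$ for its geometric generic fiber over $F_n$, a connected curve. For a sufficiently large finite extension $L/F_n$, the scheme ${\rm Spec}(A_n\otimes_{\OO_{F_n}}\OO_L)$ has a minimal semistable modification, the {\it stable model} of $\X(\pi^n)$. This is the modification that has to be made at each supersingular point of a classical or Drinfeld modular curve of full level.

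Stable reductions were first computed one level at a time: $X_0(p^2)$ by Edixhoven \cite{E}, $X_0(p^3)$ by Coleman--McMurdy \cite{CM}, and $\X(\pi^2)$ in equal characteristic by Tsushima \cite{T1}. Imai and Tsushima \cite{IT} treated the level $K_1(\pi^3)$, including $p=2$, where a supersingular elliptic curve appears. For odd $q$, Weinstein \cite{W} constructed semistable coverings at all levels from affinoids around CM points, using non-abelian Lubin--Tate theory; see also \cite{T2}. He points out that his method does not give the intersection multiplicities. Helminck \cite{H} computed the metric skeleton of modular curves after pruning the trees attached to it. The pruned trees are what is missing from the Arakelov computations of \cite{BCD} at higher level. At level $p$, the stable model comes from blowing up the supersingular points; see Temkin \cite{Te} for a modular description of that blow-up.

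In this paper, we give the ideal that has to be blown up at every level. Let $\mathcal{F}_u$ be the universal deformation over $\hat\OO^{\rm ur}[[u]]$, in coordinates with $[\pi]_u(X)\equiv uX^q$ modulo $(\pi,X^{q+1})$ as in \cite{GH}. Let $X_n,Y_n\in A_n$ be the Drinfeld basis, and put $X_j=[\pi^{n-j}]_u(X_n)$, $Y_j=[\pi^{n-j}]_u(Y_n)$. We set
\begin{equation}\label{Hn}
E(X)=\log_u'([\pi]_uX)\cdot\frac{\partial[\pi]_u(X)}{\partial u},\qquad
H_X=\sum_{j=1}^n\pi^{j-1}E(X_j),\qquad H_Y=\sum_{j=1}^n\pi^{j-1}E(Y_j).
\end{equation}
Then $H_X,H_Y\in A_n$. In equal characteristic one can take $[\pi]_u(X)=\pi X+uX^q+X^{q^2}$, and then simply
$$H_X=X_1^q+\pi X_2^q+\cdots+\pi^{n-1}X_n^q.$$

Let $\Omega=\mathbb{P}^1\setminus\mathbb{P}^1(F)$, regarded as a Berkovich space with coordinate $z$. It contains the Bruhat--Tits tree $\BT$, with edges of length $1$. Let $o$ be the Gauss point. For $P\in\Omega$, let $\tau(P)$ be the nearest point of $\BT$, let $\sigma(P)$ be the distance from $P$ to $\tau(P)$, and let $|\tau(P)|$ be the distance from $\tau(P)$ to $o$. The {\it special points of depth} $m\in\frac12\Z_{\ge0}$ are the ${\rm GL}_2(F)$-translates of the following points.
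\begin{itemize}
\item For $m=0$, the point $o$.
\item For an integer $m\ge1$, the maximal point of a disc $v(z-z_1)\ge\sigma_m$. Here $\OO[z_1]$ is the ring of integers of the unramified quadratic extension, $\sigma_m=\frac m2$ for even $m$, and $\sigma_m=\frac{m-1}2+\frac q{q+1}$ for odd $m$.
\item For $m\notin\Z$, the maximal point of a disc $v(z/z_1-1)\ge(m-\epsilon)/2$. Here we choose an Eisenstein polynomial $f=Z^2-bZ+c$ over $F$ and put
\begin{equation}\label{eps}
\mathfrak{d}=\min\bigl(v(2),v(b)-\tfrac12\bigr),\qquad\epsilon=\min(\mathfrak{d},m/3).
\end{equation}
If $p$ is odd, $z_1$ is a root of $f$. If $p=2$, it is a root of $f(Z)^2-\lambda Z$, where $\lambda\in F$ and $v(\lambda)=m+\frac32$.
\end{itemize}
Let $\T$ be the convex hull of all special points. Let $\T_n$ be the convex hull of those with $|\tau(P)|+m\le n-1$; it is a finite tree. We define
$$\nu(P)=\begin{cases}q+1&\text{if }P\in\BT,\\
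q^3&\text{if $P$ is special of odd integral depth},\\
q&\text{if $P$ is special of even integral depth }m>0,\\
q&\text{if $\tau(P)$ is the midpoint of an edge and }\sigma(P)\in\frac14\Z_{>0},\\
1&\text{otherwise.}\end{cases}$$
Let $S_n\subset\T_n$ consist of the special points, the branch points of $\T_n$, and the points outside $\BT$ with $\nu(P)>1$. If $P\in S_n$ lies in the closed unit disc, we write it as the maximal point of $v(z-z_P)\ge v(\pi_P)$ with $z_P,\pi_P\in\OO_L$, and put
$$I_P=(H_Y-z_PH_X,\ \pi_PH_X).$$
Otherwise we use the coordinate $1/z$ and exchange $X$ and $Y$. Our main result is the following.

\begin{theorem}\label{main}
For every $F$, every $n\ge1$ and every sufficiently large $L$, the stable model of $\X(\pi^n)$ is the normalization of the blow-up of ${\rm Spec}(A_n\otimes_{\OO_{F_n}}\OO_L)$ along $\prod_{P\in S_n}I_P$.
\end{theorem}

For $p=2$, quadratic centers do not suffice. Indeed $v(f(z))=1+m/2$ throughout a special disc of depth $m\notin\Z$, so the disc has no point of degree less than $4$ over $F$. The proof of Theorem \ref{main} requires the exact position of every component, and it yields the whole exceptional fiber.

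\begin{theorem}\label{fiber}
The dual graph of the exceptional fiber is a tree. It maps onto $\T_n$, bijectively over $\T_n\cap\BT$, and its vertices are the points over $S_n$. At each vertex over $P$, exactly $\nu(P)$ edges lie over each edge of $\T_n$ that leads from $P$ away from $\BT$. The widths are those of Table 1. A component is rational unless it lies over a special point, in which case it has the following affine model:
$$\begin{array}{ll}
m=0:&\xi Y^q-\xi^qY=1,\\
m\in\Z_{>0}:&Y^q-Y=\xi^{q+1},\\
m\notin\Z,\ p\ne2:&Y^q-Y=\xi^2,\\
m\notin\Z,\ p=2,\ m>3\mathfrak{d}:&Y^2+Y=\xi^{q+1},\\
m\notin\Z,\ p=2,\ m\le3\mathfrak{d},\ 3\nmid2m:&Y^2+Y=\xi^3,\\
m\notin\Z,\ p=2,\ m\le3\mathfrak{d},\ 3\mid2m:&Y^2+Y=c_1(\xi^{2q+1}+\xi^{q+2})+c_2\xi^{q+1}.
\end{array}$$
In the last line $c_1\in k^\times$ and $c_2\in k$ depend on the component, and $c_2\ne0$ if and only if $m=3\mathfrak{d}$.
\end{theorem}

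For odd $q$, the list of curves and the shape of the tree are due to Weinstein \cite{W}. The elliptic curve of depth $\frac12$ is that of \cite{IT}. Beyond full level, Theorem \ref{anyK} gives the components and widths for every open subgroup of ${\rm SL}_2(\OO)$, and Theorem \ref{drin} gives the stable models of the Drinfeld coverings. We do not determine the smallest possible $L$, nor the inertia action, which \cite{T1} computes for $n=2$.

We start from Weinstein's equation for the curve $\M$ of infinite level. As in Hansen's appendix to \cite{JL}, we project $\M$ to a punctured perfectoid disc; this is an abelian covering. In Section 3 we express each of its characters through an exact phase function. In Section 4 we find, around every point, the disc on which a given character has nontrivial good reduction. This accounts for all points of $\M$, so no genus count is needed. In Section 5 we descend to finite level. The idea of blowing up along a truncated Hodge--Tate map appears in Pilloni--Stroh \cite{PS}, and the relation between that map and the Bruhat--Tits tree goes back to \cite{FGL}.

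\begin{notation}
Let $\C$ be a complete algebraically closed extension of $F$ with residue field $\bar k$ and $v(\pi)=1$. Enlarging $\C$ does not change skeleta or genera, so we assume $v(\C^\times)=\mathbb{R}$. Points of analytic spaces are points of rank one. For a function on an affinoid, $v$ denotes its minimal valuation. We write $\alpha\sim\alpha'$ if $v(\alpha-\alpha')>v(\alpha)$, and $\alpha\equiv\alpha'$ if $v(\alpha-\alpha')>0$. Reductions of perfectoid spaces are taken up to perfection. We put $G={\rm SL}_2(F)$, $K_n=\ker({\rm SL}_2(\OO)\to{\rm SL}_2(\OO/\pi^n))$, $\mathbf{n}(e)=\left(\begin{smallmatrix}1&e\\0&1\end{smallmatrix}\right)$ and $N=\mathbf{n}(F)$. Let $D$ be the quaternion division algebra over $F$, with involution $d\mapsto d^*$, and let $J$ be its group of elements of reduced norm $1$.
\end{notation}

\section{Preliminaries}
\subsection{The curve of infinite level}
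We recall some results from \cite[Section 2]{W}, \cite[Sections 6 and 7]{SW}, \cite{FGL} and \cite[Chapter II]{FS}. Let $\HH$ and $\UU$ be the universal covers of the formal $\OO$-modules of heights $2$ and $1$. They are the $F$-vector spaces of sections of $\OO(1/2)$ and $\OO(1)$ on the Fargues--Fontaine curve, and both are perfectoid open unit discs. Sums of their points refer to the group law, which is ordinary addition up to terms smaller than the larger summand. The algebra $D$ acts on $\HH$. The $(q^2-1)$-th roots of unity act as scalars on the coordinate, and a uniformizer $\Pi$ with $\Pi^2=\pi$ acts by $x\mapsto x^q$. We have $F$-linear functions and an alternating $F$-bilinear map
\begin{equation}\label{delta}
\ell_j(x)=\sum_{i\in\Z}\pi^{-i}x^{q^{2i+j}}\quad(j=0,1),\qquad
\delta(x,y)=\sum_{i\in\Z}\bigl(x^{q^{2i}}y^{q^{1-2i}}-y^{q^{2i}}x^{q^{1-2i}}\bigr)\in\UU,
\end{equation}
with $\delta(dx,y)=\delta(x,d^*y)$. The logarithm $\ell:\UU\to\mathbb{G}_a$ is a pro-\'etale torsor under its kernel $Ft$, and we choose $t$ with $v(t)=1/(q-1)$. The pairing $\langle x,y\rangle=\ell(\delta(x,y))$ is a nonzero constant times $\ell_0(x)\ell_1(y)-\ell_1(x)\ell_0(y)$.

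\begin{theorem}\label{known}
Let $\M=\{\Phi=(x,y)\in\HH^2\mid\delta(x,y)=t\}$. The group $\Gamma$ of pairs $(g,d)\in{\rm GL}_2(F)\times D^\times$ with $\det g={\rm Nrd}\,d$ acts on $\M$ by $\Phi\mapsto d^{-1}\Phi g$.
\begin{enumerate}
\item $\M$ is the limit of the curves $\X(\pi^n)=\M/K_n$.
\item Define $z$ by $\ell_j(y)=z\ell_j(x)$ for $j=0,1$, and put $w=\ell_0(x)/\ell_1(x)$. Then $z:\M\to\Omega$ is a pro-\'etale $J$-torsor and $w:\M\to\mathbb{P}^1$ is a pro-\'etale $G$-torsor.
\item The map $x:\M\to\HH\setminus\{0\}$ is a pro-\'etale $N$-torsor.
\end{enumerate}
\end{theorem}
Assertion 3 comes from the exact sequence $0\to\OO\to\OO(1/2)\to\OO(1)\to0$ defined by a nonzero section $x$, whose second map is $\delta(x,\cdot)$.

Suppose that $z(\Phi)$ is a root of $f=Z^2-bZ+c\in F[Z]$. Then $(y,by-cx)$ has the same $z$ as $\Phi$, so it equals $\varpi\Phi$ for some $\varpi\in D^\times$. Thus $y=\varpi x$ and $f(\varpi)=0$. We call $\Phi$ a {\it CM point}. We allow $f$ to be inseparable.

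\subsection{Artin--Schreier torsors and coverings of discs}
We scale $\ell$ so that it maps the disc of radius $|t|$ onto the closed unit disc. Let $\psi:F\to\mathbb{Q}_p/\Z_p$ be a character that is trivial on $\pi\OO$ but not on $\OO$. For a function $\phi$, let $\A(\phi)$ be the pull-back by $\phi$ of the push-out of $\ell$ along $\psi$. It is additive in $\phi$, and canonically trivial if $v(\phi)>0$. For a suitable $\psi$, and after multiplying $\ell$ by a unit, it is the torsor
\begin{equation}\label{AS}
Y^p-Y=\phi\quad({\rm char}\,F=p),\qquad\log Y=(-p)^{1/(p-1)}\phi\quad({\rm char}\,F=0).
\end{equation}
Indeed, in characteristic $0$ the character $\psi$ is induced by a homomorphism from the Lubin--Tate group $\UU/\pi\OO t$ to $\hat{\mathbb{G}}_m$, by Cartier duality \cite{Ta}. The valuation of the constant is found by comparing the largest open discs on which the two torsors split. In characteristic $p$, for $t'\in\UU$ the quotient of sections $t'/t$ is a Frobenius-invariant meromorphic function of the variable $\pi$. It has simple poles along one Frobenius orbit, with residue proportional to $\ell(t')$. Its constant Laurent coefficient $Y_0$ on an adjacent annulus therefore satisfies $Y_0^q-Y_0={\rm const}\cdot\ell(t')$, and we take $Y=Y_0+Y_0^p+\cdots+Y_0^{q/p}$.

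In both cases, if $v(\phi)\ge0$, then $\A(\phi)$ reduces to the torsor $\AS(\bar\phi):Y^p-Y=\bar\phi$. The compositum of the $\AS(e\bar\phi)$ for $e\in k$ is $Y^q-Y=\bar\phi$.

\begin{lemma}\label{disc}
Consider a finite \'etale Galois covering of a closed disc or a circle, ordinary or perfectoid, with maximal point $P$.
\begin{enumerate}
\item If it is unramified at $P$, it comes from an \'etale covering of the reduction. In particular it is trivial on every residue class, and it is trivial if $P$ splits completely.
\item If it is connected and its group is a $p$-group, there is only one point over $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
The perfectoid case descends to a finite layer, so we consider the ordinary case. The power-bounded functions upstairs form a finite free module over those downstairs. The discriminant is invertible on the generic fiber and has absolute value $1$ at $P$, so it is a unit. This proves 1. A proper decomposition group would lie in a normal subgroup of index $p$, contradicting 1.
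\end{proof}

\subsection{Skeleta and widths}\label{skel}
We use the following standard facts; see \cite{Du} and \cite[Section 2]{CM}. For an open subgroup $K\subset{\rm SL}_2(\OO)$, the curve $\X_K=\M/K$ is a wide open space. If it has no loops and has a point of positive genus, its skeleton is the convex hull of its ends and its points of positive genus. The vertices of the skeleton are its points of positive genus or of valence at least $3$. They correspond to the exceptional components of the stable model. The edges correspond to annuli, and the length of an edge is the width of the annulus. A morphism of local degree $e$ along an arc multiplies lengths by $e$.

Let $\eta\in\M$ have stabilizer $G_\eta$ in $G$, and let $\eta_K$ be its image in $\X_K$. By Theorem \ref{known}, the local degree of $w$ at $\eta_K$ is $[G_\eta:K\cap G_\eta]$. The residue curve at $\eta_K$ is, up to a purely inseparable map, the quotient by $K\cap G_\eta$ of the residue curve at $\eta$.

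\section{Balls in $\M$}
\subsection{Reduced points}
We call $\Phi$ {\it reduced} if $v(x)\le v(y)\le qv(x)$, and if $y/x$ does not reduce to an element of $k$ when $v(x)=v(y)$. The function $(e_1,e_2)\mapsto\log_{q^2}v(e_1x+e_2y)$ is an additive norm on $F^2$. By choosing an orthogonal basis, we see that every point is $\Gamma$-equivalent to a reduced one.

Let $\Phi$ be reduced, and put $a=q(v(y)-v(x))$. The convex function $q^iv(x)+q^{1-i}v(y)$ of $i\in\Z$ is minimal exactly at $i=1$ if $a>0$, and at $i=0,1$ if $a=0$. Hence (\ref{delta}) gives
\begin{equation}\label{lead}
t\sim xy^q-x^qy,\qquad v(x)=\frac1{q^2-1}-\frac a{q(q+1)},\qquad0\le a\le\frac12.
\end{equation}
It follows that $\ell_1(x)\sim x^q$, $\ell_1(y)\sim y^q$ and $z\sim(y/x)^q$. If $a>0$, we also have $\ell_0(x)\sim x^{q^2}/\pi$. Thus $v(z)=a$, and $\tau(z)$ is the maximal point $\tau_a$ of the disc $v(z)\ge a$. The points $\tau_a$ form a fundamental domain for ${\rm GL}_2(F)$ on $\BT$, and $\tau_a$ has the same stabilizer as the class of the norm above. So, conversely, $\Phi$ is reduced whenever $\tau(z)=\tau_a$ with $0\le a\le\frac12$.

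\subsection{The balls $\B_\rho$}
We fix a reduced point $\Phi_0=(x_0,y_0)\in\M(\C)$, and put $z_0=z(\Phi_0)$ and $a=v(z_0)$. We write
$$x=x_0+r,\qquad y=y_0+s,\qquad W(r)=\langle x_0,r\rangle,\qquad V(r)=\ell_1(r)/\ell_1(x_0).$$
When the argument is omitted, it is $r$. The map $W:\HH\to\mathbb{G}_a$ is a torsor under $Fx_0+Fy_0$. Let $\HH_\rho$ be the identity component of $\{v(W)\ge\rho-a\}$. It is a closed disc centered at $0$, and the leading term of $W$ on it is an additive polynomial. We write $\|r\|\ge\rho$ for $r\in\HH_\rho$.

By the estimate leading to (\ref{lead}), $\delta(y_0,\cdot)$ maps the disc of radius $|x_0|$ onto the disc of radius $|t|$. The map $\delta(x_0,\cdot)$ does the same for the disc of radius $|y_0|$. Since $\langle y_0,r\rangle=z_0W$, we get $\|x_0\|=0$, $\|y_0\|=a$ and
\begin{equation}\label{norm}
\|e_1x_0+e_2y_0\|=v(e_1+e_2z_0)\qquad(e_1,e_2\in F).
\end{equation}

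For $\rho>0$, the {\it ball of order $\rho$} with center $\Phi_0$ is the connected component $\B_\rho$ of $x^{-1}(x_0+\HH_\rho)$ containing $\Phi_0$. It is a Galois covering of $\HH_\rho$ whose group is a compact subgroup $N_\rho$ of $N$. By Lemma \ref{disc}, its Shilov boundary is a single point, which we call its maximal point.

\begin{lemma}\label{ball}
The balls $\B_\rho$ are exactly the connected components through $\Phi_0$ of the inverse images of the discs $v(z/z_0-1)\ge\sigma$ with $\sigma>0$.
\end{lemma}
\begin{proof}
The reduced locus is closed. On it, by (\ref{lead}), the leading term of $x$ or that of $z$ determines the leading terms of $x$ and $y$ up to finitely many choices. Hence $\{x\sim x_0,\ y\sim y_0\}$ is open and closed in both $\{x\sim x_0\}$ and $\{z\sim z_0\}$. In particular, a component $\B'$ of the second kind has Galois group contained in the pro-$p$ group $1+\Pi\OO_D$, so it too has a single Shilov point.

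Let $\eta$ be the maximal point of $\B_\rho$. Every function $|z-{\rm const}|$ attains its maximum on $\B_\rho$ at $\eta$. So $z(\eta)$ is the maximal point of a disc containing $z(\B_\rho)$. The corresponding $\B'$ contains $\B_\rho$ and has Shilov point $\eta$. The same argument applied to $r$ gives $\B'\subset\B_\rho$. By symmetry every $\B'$ arises in this way.
\end{proof}

We obtain an increasing bijection $\rho\mapsto\sigma(\rho)$ of $(0,\infty)$. The function $w-w(\Phi_0)$ is $W$ times a function of constant absolute value. Hence $\rho$ measures length in the $w$-line, while $\sigma$ measures length in $\Omega$. Both are $\Gamma$-invariant and independent of the center of the ball.

\subsection{Phase functions}
From $\ell_j(y)=z\ell_j(x)$ we get $W(s)=zW$, $\langle y_0,s\rangle=z_0zW$ and
\begin{equation}\label{zz}
\langle r,s\rangle=-W\cdot(z-z_0),\qquad(1+V)(z-z_0)=V(s)-z_0V.
\end{equation}
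For $f=Z^2-bZ+c\in F[Z]$, we put $\Psi_f=\delta(y_0,s)+\delta(cx_0-by_0,r)$. This is a map $\M\to\UU$, and for $g\in G$ we have
\begin{equation}\label{phase}
\ell(\Psi_f)=W\cdot\bigl(f(z_0)+z_0(z-z_0)\bigr),\qquad\Psi_f(\Phi_0g)=-\bigl(g_{12}-b(g_{11}-1)-cg_{21}\bigr)t.
\end{equation}
For $\beta\in F$, let $\LL_\beta$ be the push-out of the $N$-torsor $x$ along $\mathbf{n}(e)\mapsto\psi(-\beta e)$. By Pontryagin duality, $N_\rho$ is the annihilator of the group of those $\beta$ for which $\LL_\beta$ is trivial on $\HH_\rho$.

\begin{lemma}\label{ident}
Let $\phi$ be a function on $\HH_\rho$.
\begin{enumerate}
\item If $\phi\equiv\beta\ell(\Psi_f)$ on $\B_\rho$, then $\LL_\beta\simeq\A(\phi)$ on $\HH_\rho$.
\item If $\phi\equiv\beta W\cdot(z-z_0)$ on $\B_\rho$, then $\A(\phi)$ is trivial on $\HH_\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $\beta\Psi_f$ and the canonical trivialization of $\A(\phi-\beta\ell(\Psi_f))$ trivialize $\A(\phi)$ on the connected space $\B_\rho$. So $\A(\phi)$ is given by a character of $N_\rho$, which can be read off on the fiber $\Phi_0N_\rho$. There $\phi-\beta\ell(\Psi_f)$ is constant, and $\beta\Psi_f(\Phi_0\mathbf{n}(e))=-\beta et$. This proves 1. For 2 we use $-\beta\delta(r,s)$, which vanishes on that fiber.
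\end{proof}

We say that a torsor has {\it critical order} $\rho$ if its restriction to $\HH_\rho$ comes from a nontrivial torsor on the reduction. By Lemma \ref{disc}, it is then trivial on $\HH_{\rho'}$ for $\rho'>\rho$, and ramified at the maximal point of $\HH_{\rho'}$ for $\rho'<\rho$. We will see that every $\LL_\beta$ either is trivial on all $\HH_\rho$ or has a critical order. Therefore {\it the residue curve at the maximal point of $\B_\rho$ is the compositum of the reductions of the $\LL_\beta$ of critical order $\rho$.} We call a reduction {\it additive} if it is $\AS$ of an additive polynomial. A compositum of additive reductions is a connected isogeny onto $\mathbb{G}_a$, so it has genus $0$.

\begin{lemma}\label{linear}
The torsor $\A(\alpha W)$ depends only on the coset $\alpha+F+Fz_0$ in $\C$. If $\alpha\ne0$ has minimal absolute value in this coset, it has critical order $a-v(\alpha)$ and additive reduction.
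\end{lemma}
\begin{proof}
The map $\delta(e_1x_0+e_2y_0,\cdot)$ lifts $(e_1+e_2z_0)W$ to $\UU$. So the torsors $\A(\alpha'W)$ with $\alpha'\in F+Fz_0$ are trivial on $\HH$, and on the $W$-line they are all the characters of the covering $W$. Hence $\A(\alpha W)$ is trivial on $\HH_\rho$ if and only if some $\A((\alpha-\alpha')W)$ is trivial on the disc $v(W)\ge\rho-a$. The latter means $v(\alpha-\alpha')+\rho-a>0$.
\end{proof}

Finally, for $\varpi\in D$ we put $y'=y_0-\varpi x_0$ and $s'=s-\varpi^*r$. Since $W(\varpi^*r)=\langle\varpi x_0,r\rangle$, we have
\begin{equation}\label{sprime}
W(s')=(z-z_0)W+\langle y',r\rangle.
\end{equation}
As $\B_\rho$ is connected and $s'(\Phi_0)=0$, a bound $v(W(s'))\ge\rho'-a$ on $\B_\rho$ implies $\|s'\|\ge\rho'$ there.

\section{Reduction of the balls}
We keep the center $\Phi_0$. We choose $f=Z^2-bZ+c$ with $|f(z_0)|$ minimal, and put $\theta=v(f(z_0))-2a\in[0,\infty]$. The {\it level} of $\beta$ is $m=-v(\beta)-a$. On $\B_\rho$, (\ref{phase}) gives
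$$v(\beta\ell(\Psi_f))\ge\rho+\min(\theta,\sigma(\rho))-m.$$
Thus $\LL_\beta$ is trivial on every $\HH_\rho$ if $m\le0$. For $m>0$ we define $\rho_m$ by $\rho_m+\min(\theta,\sigma(\rho_m))=m$. We will show that this is the critical order, except in the case treated in subsection \ref{wild}.

\subsection{Calculation away from CM points}\label{away}
Assume $\theta<\sigma(\rho_m)$. Then $\beta\ell(\Psi_f)\equiv\beta f(z_0)W$ on $\B_{\rho_m}$. By Lemmas \ref{ident} and \ref{linear}, $\LL_\beta$ has critical order $\rho_m$ and additive reduction.

In the remaining cases $\theta>0$. Comparing the valuations of $z_0^2$, $bz_0$ and $c$ leaves two possibilities. Either $a=0$ and $f$ is irreducible modulo $\pi$, or $a=\frac12$ and $f$ is Eisenstein.

\subsection{Calculation near an unramified CM point}\label{unr}
Assume $a=0$ and $\theta\ge\sigma(\rho_m)$. Then $\B_{\rho_m}$ contains a CM point, which we take as its center. So $f(z_0)=0$ and $y_0=\varpi x_0$. After translating by $J$, we may assume that $\varpi$ lies in the subfield $F(\mu_{q^2-1})$ of $D$. It then multiplies $\ell_1$ by $z_0$ and $\ell_0$ by the other root of $f$. Hence $\ell_0(x_0)=0$, and $W$ is a multiple of $\ell_0(r)$.

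The series (\ref{delta}) show that on $\HH_{j+\rho'}$, with $j\in\Z$ and $0\le\rho'\le1$, we have
\begin{equation}\label{sigma}
v(V)=j+\min\bigl(q\rho',\,1-(1-\rho')/q\bigr)\ge j+\rho'.
\end{equation}
By (\ref{sprime}), $v(V(s'))\ge\|s'\|\ge\rho+\sigma(\rho)$ on $\B_\rho$. So (\ref{zz}) gives $z-z_0\sim-f'(z_0)V$, and $\sigma$ is the function (\ref{sigma}). Solving $\rho+\sigma(\rho)=m$, we find $\sigma(\rho_m)=\sigma_m$ and
\begin{equation}\label{rhom}
\rho_m=\frac m2\quad(m\text{ even}),\qquad\rho_m=\frac{m-1}2+\frac1{q+1}\quad(m\text{ odd}).
\end{equation}

We have $\HH_{\rho_m}=\Pi^m\HH_0$. Write $r=\Pi^mr'$, and let $\xi$ be the reduction of $r'/x_0$. Up to order and constants, the leading terms of $\ell_0(r)$ and $\ell_1(r)$ are $\xi^{q^2}-\xi$ and $\xi^q$. Hence $\pi^{-m}W\cdot(z-z_0)$ reduces to $e(\xi^{q(q+1)}-\xi^{q+1})$ for some $e\in\bar k^\times$. The covering $Y^q-Y=e(\xi^{q(q+1)}-\xi^{q+1})$ is isomorphic to $Y^q-Y=(e^{1/q}-e)\xi^{q+1}$. It is trivial by Lemma \ref{ident}.2, so $e\in k$. By Lemma \ref{ident}.1, the characters of level $m$ give the same covering with $e\bar z_0$ in place of $e$, and $e\bar z_0\notin k$. We conclude:

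\begin{proposition}\label{propU}
If $a=0$ and $\theta\ge\sigma(\rho_m)$, the $\LL_\beta$ of level $m$ have critical order $\rho_m$. Their reductions generate the curve $Y^q-Y=\xi^{q+1}$.
\end{proposition}

\subsection{Calculation near a ramified CM point}\label{ram}
Assume $a=\frac12$ and $\theta>0$. With $\mathfrak{d}$ as in (\ref{eps}), we have $v(f'(z_0))=\frac12+\mathfrak{d}$. We put
$$U(r)=\ell_0(r)/\ell_0(x_0),\qquad T=V-U.$$
Then $\langle r,r'\rangle=\gamma(U(r)V(r')-V(r)U(r'))$ and $W=\gamma T$ for a constant $\gamma$. On $\HH_0$ we have $U\sim(r/x_0)^{q^2}$ and $V\sim(r/x_0)^q$, so $v(\gamma)=-\frac12$. The series $U$ and $V$ have no exponent in common. Hence $\min(v(U),v(V))=\rho$ on $\HH_\rho$. It follows that
$$v\langle r,r'\rangle\ge\|r\|+\|r'\|-\tfrac12,\qquad\|dr\|=v(d)+\|r\|\quad(d\in D).$$

Suppose that $\varpi\in D$ is a root of $f$ with $\|y'\|\ge\frac12+\theta'$ for some $\theta'>0$. Modulo valuations greater than $\frac12$, the matrix of $\varpi$ on $(U,V)$ is antidiagonal and sends $(1,1)$ to $(z_0,z_0)$. So it is $z_0\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, and the matrix of $\varpi^*$ is its negative. Evaluating at $r=x_0$ to find the coefficient of $V$, we get $V(\varpi^*r)=\kappa T+(b-z_0+V(y'))V$ with a constant $\kappa\sim z_0$. Then (\ref{zz}) reads
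\begin{equation}\label{key}
(1+V)(z-z_0)=\kappa T+\bigl(V(y')-f'(z_0)\bigr)V+V(s').
\end{equation}
By (\ref{sprime}), $\|s'\|\ge\frac12+\rho+\min(\sigma(\rho),\theta')$ on $\B_\rho$. Therefore
\begin{equation}\label{first}
z-z_0\sim-z_0(U+V),\qquad\sigma(\rho)=\rho,\qquad\|s'\|\ge\tfrac12+\rho+\min(\rho,\theta').
\end{equation}

We claim that such a $\varpi$ exists with $\theta'=\theta$. Let $z_1$ be a root of $f$ nearest to $z_0$, and put $\rho'=v(z_1/z_0-1)$. Then $\theta=\rho'+\min(\rho',\mathfrak{d})$. If $z_1=z_0$ the claim is clear. Otherwise the ball around $\Phi_0$ with $\sigma=\rho'$ contains a CM point $(x_1,\varpi x_1)$. We apply (\ref{first}) with this center and $\theta'=\infty$. In its coordinates $y_0-\varpi x_0=s'+(\varpi^*-\varpi)r$, which has norm at least $\frac12+\rho'+\min(\rho',\mathfrak{d})$. This proves the claim, and from now on $\theta'=\theta$.

Let $j$ be an integer. For a suitable coordinate $\xi$ on the reduction of $\HH_\rho$, the leading terms of $(U,V)$ are
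\begin{equation}\label{UV}
\begin{array}{c|cc}
&j\text{ even}&j\text{ odd}\\\hline
2\rho=j&z_0^j(\xi^q,\xi)&z_0^j(\xi,\xi^q)\\
j<2\rho<j+1&{\rm const}\cdot(0,\xi)&{\rm const}\cdot(\xi,0).
\end{array}
\end{equation}
For $j=0$ this is read from the series, and the general case follows by applying $\varpi^j$. The torsors $\A(eW)$ with $e\in\OO$ are trivial on $\HH_{1/2}$, so (\ref{UV}) shows that $\gamma z_0$ reduces to an element of $k^\times$.

Now assume $\theta\ge\sigma(\rho_m)$. Then $\rho_m=m/2\notin\frac12\Z$. By (\ref{phase}), (\ref{first}) and (\ref{UV}), $\beta\ell(\Psi_f)$ reduces on $\B_{m/2}$ to $e\xi^2+e'\xi$. Here $e\ne0$, and $e'=0$ if $\theta>m/2$. We conclude:

\begin{proposition}\label{propR}
Let $a=\frac12$. If $p$ is odd and $\theta\ge m/2$, the $\LL_\beta$ of level $m$ have critical order $m/2$, and their reductions generate the curve $Y^q-Y=\xi^2$. The same holds if $p=2$ and $\theta>m/2$, and then the reductions are additive.
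\end{proposition}

\subsection{Analysis of the case $p=2$, $\theta=m/2$}\label{wild}
Here $a=\frac12$, and $\AS(e\xi^2+e'\xi)$ can be trivial, so we pass to a larger ball. With $\epsilon$ as in (\ref{eps}), we put $\rho^*=(m-\epsilon)/2$. Then
$$0<\epsilon=\min(\rho^*,\mathfrak{d})\le\rho^*<\theta.$$
Since $v(f(z_0))\notin\frac12\Z$, all minimal choices of $f$ give the same $\epsilon$ and the same leading term of $f(z_0)$. By (\ref{phase}) and (\ref{key}), on $\B_{\rho^*}$ we have
\begin{gather}
\beta\ell(\Psi_f)\equiv\alpha T+\Lambda T^2+R,\label{exp}\\
\alpha=\beta\gamma f(z_0),\qquad\Lambda=\beta\gamma z_0\kappa,\qquad R=\beta\gamma z_0T\bigl(V(s')-\kappa TV-f'(z_0)V\bigr).\nonumber
\end{gather}
Here $v(\alpha)=-m/2$, $v(\Lambda)=-m$ and $v(R)\ge0$.

\smallskip\noindent{\it The term $R$.} The map $s'$ takes values in $\HH_{1/2+2\rho^*}$, and $T(s')\sim z_0T^2$ by (\ref{sprime}). We use (\ref{UV}) for both $r$ and $s'$. There are four cases.

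(a) $m\le3\mathfrak{d}$ and $3\nmid2m$. Then $\rho^*=m/3<\mathfrak{d}$, so $f'(z_0)V$ is negligible. If $\rho^*\in\frac16+\Z$, then $V\sim T$ and $V(s')$ is negligible. If $\rho^*\in\frac56+\Z$, then $V$ is negligible and $V(s')\sim T(s')$. In both cases $\bar R$ is a nonzero multiple of $\xi^3$.

(b) $m\le3\mathfrak{d}$ and $3\mid2m$. Then $\rho^*=j/2$ with $j$ odd. Let $\xi'$ be the coordinate of $s'$ in (\ref{UV}). The relation $T(s')\sim z_0T^2$ says that $\xi'^q+\xi'=(\xi^q+\xi)^2$. The ball is connected and both coordinates vanish at $\Phi_0$, so $\xi'=\xi^2$. Thus
$$\bar R=(\xi^q+\xi)(c_1\xi^{q+1}+c_2\xi^q),$$
where $c_1$ is the reduction of $\beta\gamma z_0^{3j+2}$ and $c_2/c_1$ is that of $f'(z_0)/z_0^{j+1}$. Since $z_0^2\sim-c$, we have $c_1\in k^\times$. Moreover $c_2\ne0$ exactly when $m=3\mathfrak{d}$. In that case $f'(z_0)\sim-b$, so $c_2\in k$.

(c) $m>3\mathfrak{d}$ and $\mathfrak{d}<v(2)$. Only $f'(z_0)V$ contributes. We have $\mathfrak{d}\in\frac12+\Z$, so $\rho^*\in\frac12\Z$. Hence $\bar R$ is a nonzero multiple of $\xi^{q+1}$ plus an additive polynomial.

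(d) $m>3\mathfrak{d}$ and $\mathfrak{d}=v(2)$. Again only $f'(z_0)V$ contributes. Now $\rho^*\notin\frac12\Z$, and $\bar R$ is a multiple of $\xi^2$.

In each case $R$ is congruent to a function on $\HH_{\rho^*}$, which we again denote by $R$.

\smallskip\noindent{\it The quadratic term.} Choose $\ii\in\C$ with $\ii^2=-1$. For a function $Q$, put $Q_1=(1+\ii)Q$. We claim that $\A(Q+\ii Q^2)$ is trivial if $v(Q)>-v(2)/2$. In characteristic $2$ this is clear. In characteristic $0$, the torsor is $\log Y=(\ii-1)Q_1-Q_1^2$ by (\ref{AS}). As with Dwork's splitting functions, the Artin--Hasse exponential gives the section $Y={\rm AH}(\ii Q_1)/{\rm AH}(Q_1)$. If $v(Q)=-v(2)/2$, we pass to the unramified covering $S^2+S=Q_1$, on which
\begin{equation}\label{witt}
\tfrac12\bigl((\ii-1)Q_1-Q_1^2+\log(1+(1+\ii)S)\bigr)\equiv S+S^2+S^3+S^8.
\end{equation}
So the torsor is unramified in this case too.

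Choose $\alpha_0$ with $\ii\alpha_0^2=\Lambda$, and take $Q=\alpha_0T$. Then $v(Q)=-\epsilon/2$ on $\HH_{\rho^*}$. By (\ref{exp}) and Lemma \ref{ident}, on this disc
\begin{equation}\label{three}
\LL_\beta\simeq\A((\alpha-\alpha_0)T)+\A(Q+\ii Q^2)+\A(R).
\end{equation}
The middle term is trivial in cases (a)--(c), and is described by (\ref{witt}) in case (d). So the sum of the last two terms is unramified, and its reduction is not additive. If the first term has critical order greater than $\rho^*$, then $\LL_\beta$ has the same critical order and additive reduction. Otherwise $\LL_\beta$ has critical order $\rho^*$, and we call $\beta$ {\it exceptional}.

\smallskip\noindent{\it The position of the ball.} We write $e\approx e'$ for $v(e/e'-1)\ge\epsilon$. As $\epsilon\le v(2)$, the condition $v(e/e'-1)\ge\epsilon/2$ is equivalent to $e^2\approx e'^2$. By Lemma \ref{linear}, $\beta$ is exceptional if and only if $v(\beta\gamma f(z_0)/\alpha_0-1)\ge\epsilon/2$ for some choice of $f$, that is,
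\begin{equation}\label{exc}
f(z_0)^2\approx\frac{\kappa}{\ii\gamma\beta}\,z_0.
\end{equation}

We show that $\kappa/(\ii\gamma)\approx e$ for some $e\in F$. Put $m'=m+\frac12\in\Z$, and choose $\alpha_1$ with $\ii\alpha_1^2=\pi^{-m'}\gamma\kappa$. For $\rho>(m'-\epsilon)/2$, (\ref{key}) gives $\pi^{-m'}W\cdot(z-z_0)\equiv\ii\alpha_1^2T^2$ on $\B_\rho$. By Lemma \ref{ident}.2 and the claim above, $\A(\alpha_1T)$ is trivial on $\HH_\rho$ for all such $\rho$. Lemma \ref{linear} then gives $\alpha_1^2\approx\gamma^2(e_1+e_2z_0)^2$ with $e_1,e_2\in F$. Finally,
$$(e_1+e_2z_0)^2=e_1^2-ce_2^2+2e_1e_2z_0+e_2^2(f(z_0)+bz_0)\approx e_1^2-ce_2^2.$$
So $e=\pi^{m'}(e_1^2-ce_2^2)$ will do.

Consequently an exceptional $\beta$ exists if and only if $f(z_0)^2\approx\lambda z_0$ for some Eisenstein $f$ and some $\lambda\in F$ with $v(\lambda)=m+\frac32$. This holds, together with $\theta=m/2$, if $z_0$ is a root of $f^2-\lambda Z$. Conversely, assume that it holds, and consider
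$$\frac{f(z_0(1+Z))^2}{\lambda z_0}-(1+Z).$$
Its constant term has valuation at least $\epsilon$. For $v(Z)=\rho^*$, the term of degree $4$ has valuation $\epsilon$ if $m\le3\mathfrak{d}$, and the term of degree $2$ has valuation $\epsilon$ if $m>3\mathfrak{d}$. Hence there is a root with $v(Z)\ge\rho^*$. So the maximal point of $z(\B_{\rho^*})$ is special of depth $m$.

\smallskip\noindent{\it The residue curve.} Let $\beta$ be exceptional. A character of level $m''>m$ has critical order $m''-\theta>\rho^*$ by subsection \ref{away}. A character of level $0<m''<m$ has critical order $m''/2$ by Proposition \ref{propR}. By (\ref{exc}), any two exceptional elements have the same leading term. Hence the characters unramified at the maximal point of $\HH_{\rho^*}$ are generated by $\beta$ and those of level at most $2\rho^*$.

In cases (a)--(c), $2\rho^*$ is not a level. So the residue curve is $Y^2+Y=\bar R+{}$(additive). In case (d), the characters of level $2\rho^*$ are the $2e\beta$ with $e\in\OO^\times$. They reduce to $\AS(\bar e\bar Q_1^2)$, and together they give the covering $\bar Q_1=\xi_1^q+\xi_1$. On it we can take $\bar S=\xi_1+\xi_1^2+\xi_1^4+\cdots+\xi_1^{q/2}$. Then $\bar S^3=\bar S^2+\bar S\xi_1+\bar S\xi_1^q$. The last two sums telescope modulo Artin--Schreier equivalence, and leave $\xi_1^2+\xi_1^{q+1}$. So by (\ref{witt}) the residue curve is $Y^2+Y=\xi_1^{q+1}+{}$(additive).

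In all cases the additive part is equivalent to a linear term. A translation of the coordinate changes its coefficient by a nonzero additive function of the translation, so we can remove it. We conclude:

\begin{proposition}\label{propW}
Let $p=2$, $a=\frac12$ and $\theta=m/2$. Every $\LL_\beta$ of level $m$ has a critical order, which is at least $\rho^*$. One of them has non-additive reduction if and only if the maximal point of $z(\B_{\rho^*})$ is special of depth $m$. In that case the residue curve of $\B_{\rho^*}$ is the one listed in Theorem \ref{fiber}.
\end{proposition}

\subsection{Residue curves and the action of ${\rm SL}_2$}
The critical orders found above are bounded away from $0$ and tend to infinity with $m$. So $N_\rho$ is open in $N$, and $N_\rho=\{\mathbf{n}(e)\mid v(e)>a\}$ for small $\rho$.

\begin{proposition}\label{curves}
The map $z$ is bijective over $\BT$. A point $\eta\in\M$ has positive genus if and only if $z(\eta)$ is special, and then its residue curve is the one listed in Theorem \ref{fiber}. If $P=z(\eta)\in\T$, exactly $\nu(P)$ directions at $\eta$ lie over each direction of $\T$ that leads from $P$ away from $\BT$.
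\end{proposition}
\begin{proof}
Let $\eta$ lie over $\tau_a$. By (\ref{lead}), $x(\eta)$ is the maximal point of a circle determined by $a$. So the fiber over $\tau_a$ is one orbit of $\{\mathbf{n}(e)\mid v(e)\ge a\}$. The elements with $v(e)>a$ fix the maximal point of $\B_\rho$ for small $\rho$. Letting $\rho\to0$, we see that they fix a point of this fiber, hence all its points. A character of positive level is nontrivial on a residue class of the circle, so it is ramified at $x(\eta)$ by Lemma \ref{disc}.

If $a>0$, it follows that the fiber is one point and that the residue curve is the $\bar x$-line. If $a=0$, the remaining group $\OO/\pi\OO$ gives the irreducible covering $\bar x\bar y^q-\bar x^q\bar y=\bar t$. So again the fiber is one point, and this is its residue curve. In both cases $z\sim(y/x)^q$ gives $q+1$ directions over each direction leaving $\BT$.

Every other point with transcendental residue field is the maximal point of a ball. By subsection \ref{away} and Propositions \ref{propU}--\ref{propW}, non-additive reductions occur exactly over the special points, and they give the listed curves. It remains to compute the separable degree of the leading term of $z-z_0$ on the residue curve. For $a=0$ it is $q\cdot q^2$ or $q\cdot1$ when $\rho+\sigma$ is an odd or even integer, and $1$ otherwise. For $a=\frac12$, (\ref{UV}) contributes $q$ when $2\rho\in\Z$, Proposition \ref{propR} contributes $q$ when $2\rho\in\frac12+\Z$, and otherwise the degree is $1$. The special points of subsection \ref{wild} are leaves of $\T$, because $\theta$ and $\epsilon$ are constant on their discs. Up to perfection all these maps are \'etale over the affine line, and the assertion follows.
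\end{proof}

Over $\BT$, the group $G_\eta$ is thus the stabilizer of $z(\eta)$. On the rest of $z^{-1}(\T)$ it is as follows.

\begin{proposition}\label{stab}
Let $\eta$ be the maximal point of a ball of order $\rho$ with $z(\eta)\in\T$. Choose the center $\Phi_0$ over the point $z_1$ defining a special disc contained in $z(\B_\rho)$. Then
$$G_\eta=\bigl\{g\in G\bigm|v(g_{11}-1+g_{21}z_0)\ge\rho,\ \ v(g_{12}-b(g_{11}-1)-cg_{21})\ge a+\rho+\sigma(\rho)\bigr\}.$$
\end{proposition}
\begin{proof}
With this center $\theta\ge\sigma(\rho)$, and $\rho\le\rho^*$ in the case of subsection \ref{wild}. By the calculations above, $\LL_\beta$ is trivial on $\HH_\rho$ exactly when its level is less than $\rho+\sigma(\rho)$. So $N_\rho=\{\mathbf{n}(e)\mid v(e)\ge a+\rho+\sigma(\rho)\}$.

We have $g\in G_\eta$ if and only if $\Phi_0g\in\B_\rho$. Such a $g$ satisfies the first condition by (\ref{norm}). It satisfies the second by (\ref{phase}), because $\Psi_f$ maps $\B_\rho$ into the identity component of $\{v(\ell)\ge a+\rho+\sigma(\rho)\}$. Conversely, let $g$ satisfy both conditions. Since $\B_\rho\to\HH_\rho$ is surjective, some $g\mathbf{n}(e)$ lies in $G_\eta$. Comparing the second condition for $g$ and for $g\mathbf{n}(e)$ gives $\mathbf{n}(e)\in N_\rho$.
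\end{proof}

For $g\in G_\eta$ we have $r(\Phi g)=r+r(\Phi_0g)$ modulo $\HH_{2\rho}$. Hence $g$ acts on the residue curve by a lift of a translation of the $\xi$-line. It is the unique lift sending the class of $\Phi_0$ to that of $\Phi_0g$, and the latter class is given by (\ref{phase}).

\section{Analysis of the spaces of finite level}
\subsection{The spaces $\X_K$}
On $\BT$ we define $d\rho$ to be $\frac{q-1}{q+1}$ times the length element. By (\ref{lead}) and $w\sim x^{q^2-q}/\pi$, this is again the length element of the $w$-line.

\begin{theorem}\label{anyK}
Let $K\subset{\rm SL}_2(\OO)$ be an open subgroup. The curve $\X_K$ has no loops, and its ends are those of $\BT/K$. Its points of positive genus are images of points $\eta$ over special points. Up to a purely inseparable map, the residue curve at such an image is the quotient by $K\cap G_\eta$ of the curve listed in Theorem \ref{fiber}. The skeleton lies in $z^{-1}(\T)/K$, on which the length element is
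$$\frac{d\rho}{[G_\eta:K\cap G_\eta]}.$$
\end{theorem}
\begin{proof}
Since $N_\rho$ is open, the topological boundary of a ball is its maximal point. The same holds for its image in $\X_K$. Suppose that a loop passes through the image of the maximal point of $\B_\rho$. It meets the interior of the image of every larger ball, so it lies in all these images, and hence in the image of $\B_\rho$. If the loop leaves $\BT/K$, it contains two different points of this kind. Each lies in the image of the ball of the other, which is impossible because the order is $K$-invariant. As $\BT/K$ is a tree, there are no loops.

The image of $\BT$ in the open disc $\M/{\rm SL}_2(\OO)$ is a closed half-line, so it tends to the end of the disc. Since $\X_K$ is finite over this disc, we get the assertion on ends. The rest follows from subsection \ref{skel} and Proposition \ref{curves}.
\end{proof}

\subsection{Stable covering of $\X(\pi^n)$}\label{cover}
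\begin{lemma}\label{survive}
Let $\eta$ lie over a special point $P$ of depth $m$. If $|\tau(P)|+m\le n-1$, then $K_n$ fixes $\eta$ and acts trivially on its residue curve. Otherwise the image of $\eta$ in $\X(\pi^n)$ has genus $0$.
\end{lemma}
\begin{proof}
First let $\tau(P)=\tau_a$. By Section 4, the $\mathbf{n}(e)$ with $v(e)-a>m$ fix $\eta$ and act trivially on its residue curve. Those with $v(e)-a\ge m$ fix $\eta$, and the quotient of the curve by them is rational. The number $v(e)-a$ is the radius of the largest ball around $\tau_a$ in $\BT$ fixed pointwise by $\mathbf{n}(e)$. We call it the depth of $\mathbf{n}(e)$ at $\tau_a$. The stabilizer in ${\rm GL}_2(F)$ of a vertex or of a midpoint is transitive on $\mathbb{P}^1(F)$. So, by the action of $\Gamma$, both statements hold in terms of depth for every $P$ and every conjugate of $N$.

The group $K_n$ is topologically generated by unipotent elements, since nilpotent matrices span $\mathfrak{sl}_2(k)$. These elements have depth at least $n-|\tau(P)|$ at $\tau(P)$, which proves the first assertion. Otherwise the integer $|\tau(P)|+m$ is at least $n$. Take a ray from $\tau(P)$ through $o$, and the conjugate of $N$ fixing its end. Its elements of depth at least $m$ at $\tau(P)$ have depth at least $n$ at $o$, so they lie in $K_n$.
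\end{proof}

A ball maps onto its disc in $\Omega$. Hence $z^{-1}(\T_n)$ is the convex hull of the points in the first case of Lemma \ref{survive}. The group $K_n$ fixes it pointwise, so it embeds in $\X(\pi^n)$. By Theorem \ref{anyK}, the skeleton of $\X(\pi^n)$ consists of $z^{-1}(\T_n)$ and of $(q+1)q^{n-1}$ half-lines. The half-lines start at the vertices of $\BT$ at distance $n-1$ from $o$, and they lead to the Igusa components.

By Proposition \ref{curves}, the points of positive genus or of valence at least $3$ are exactly the points over $S_n$. A purely inseparable map of smooth curves over $\bar k$ is a Frobenius map, and our list of curves is stable under Frobenius twists. This proves Theorem \ref{fiber} except for the widths, which we compute in subsection \ref{data}.

\subsection{The blow-up}
We fix a point of $\M$ with values in a complete algebraically closed field, and let $u$ be its deformation parameter. We identify $\HH$ with the space of sequences $(X_j)_{j\ge0}$ such that $[\pi]_u(X_j)=X_{j-1}$. Then $x$ and $y$ are sequences starting with $0$ and extending the Drinfeld basis.

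Put $h=\partial_u\log_u$. Differentiating $\log_u([\pi]_uX)=\pi\log_u(X)$ with respect to $u$ gives $\pi h(X)=h([\pi]_uX)+E(X)$. The series $E$ has integral coefficients, so
$$H=\lim_{j\to\infty}\pi^jh(X_j)=h(X_0)+\sum_{j\ge1}\pi^{j-1}E(X_j)$$
is an analytic function on $\HH$. Differentiating the other identities satisfied by $\log_u$ shows that $h$ is $\OO$-linear up to integral series. Hence $H$ is $F$-linear.

We claim that $H$ is a linear combination of $\ell_0$ and $\ell_1$. Since $H(r^{q^2})=\pi H(r)$, subtracting such a combination removes all monomials $r^{q^i}$. The leading term of the remainder on any closed disc centered at $0$ is a $k$-linear polynomial without such monomials. So the remainder is zero. It follows that $H(y)=zH(x)$.

The product of the nonzero $\pi$-torsion points has valuation $1$. Therefore $\min(v(X_1),v(Y_1))\le1/(q^2-1)$. As $E(X)\equiv X^q$ modulo $(\pi,X^{q+1})$, we get
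$$\min(v(H_X),v(H_Y))\le\frac q{q^2-1}<1,\qquad v(H(x)-H_X)\ge n,\qquad v(H(y)-H_Y)\ge n.$$
We conclude:

\begin{lemma}\label{approx}
The functions $H_X$ and $H_Y$ have no common zero on $\X(\pi^n)$. At every point of $\M$, the chordal distance between $z$ and $H_Y/H_X$ is less than $|\pi|^{n-1}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Let $P\in S_n$; by symmetry we assume that it lies in the closed unit disc. We have $z(\eta)=P$ if and only if $(z-z_P)/\pi_P$ is a unit at $\eta$ whose reduction is transcendental over $\bar k$. A special point of depth $m$ has $\sigma\le m$. So $P$ is at distance at most $n-1$ from $o$, that is, $v(\pi_P)\le n-1$. By Lemma \ref{approx}, the condition is unchanged if we replace $(z-z_P)/\pi_P$ by
$$\phi_P=\frac{H_Y-z_PH_X}{\pi_PH_X}.$$

The blow-up of $\prod I_P$ is the closure of the graph of $(\phi_P)_P$ in a product of projective lines. The exceptional components of its normalization are therefore the divisorial valuations, centered at the closed point, at which some $\phi_P$ has transcendental reduction. These are the images of the points over $S_n$. By subsection \ref{cover}, they are exactly the exceptional components of the stable model. Two normal proper modifications of a two-dimensional local scheme with the same exceptional valuations are isomorphic, by Zariski's main theorem.
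\end{proof}

\subsection{The Drinfeld coverings}
For $l\in\frac12\Z_{\ge0}$, put $J_{>l}=\{d\in J\mid v(d-1)>l\}$. Then $\Sigma_l=\M/J_{>l}$ is a connected component of a Drinfeld covering of $\Omega$. Let $\T^l$ be the convex hull of the special points of depth at most $l$. We define $S^l\subset\T^l$ by the same rule as $S_n\subset\T_n$.

\begin{theorem}\label{drin}
The stable model of $\Sigma_l$ is the normalization in $\Sigma_l$ of the semistable model of $\Omega$ with vertex set $S^l$. Its dual graph and its components are described by Theorem \ref{fiber}, with $\T^l$ and $S^l$ in place of $\T_n$ and $S_n$. If $e$ edges lie over an edge of $\T^l$ of length $\omega$, each of them has width $e\omega/[J:J_{>l}]$.
\end{theorem}
\begin{proof}
Let $\eta$ lie over a special point of depth $m>0$. Let $\Phi_0$ be any center of its ball, whose order $\rho$ is less than $m$. We take $f$ and $\varpi$ as in Section 4. We only need $v(f(z_0))>2a$ and $\|y_0-\varpi x_0\|>a$, so one choice serves for all centers.

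Let $d=1+d_1\in J$ with $v(d_1)\ge m$. Since $\|d_1x_0\|\ge m$, we can write $d\Phi_0=\Phi'\mathbf{n}(e)$ with $\Phi'\in\B_m$. We compute $\Psi_f(d\Phi_0)$ modulo the identity component of $\{v(\ell)>a+m\}$, which contains $\Psi_f(\Phi')$. On the one hand it is $e\,\delta(y_0,dx_0)$, and $\delta(y_0,dx_0)\sim-t$. On the other hand, replacing $y_0$ by $\varpi x_0$ in the definition of $\Psi_f$ gives
$$\delta\bigl(\varpi x_0,(d_1\varpi-\varpi^*d_1)x_0\bigr),\qquad\text{where}\quad d_1\varpi-\varpi^*d_1={\rm Trd}(d_1\varpi)+\varpi^*{\rm Nrd}(d_1).$$
Hence $v(e-{\rm Trd}(d_1\varpi))>a+m$. As $\Phi'$ and $\Phi_0$ lie in the same residue class of $\B_\rho$, the element $d$ fixes $\eta$ and acts on its residue curve as $\mathbf{n}({\rm Trd}(d_1\varpi))$.

This trace takes every value in $\pi^{a+m}\OO/\pi^{a+m+1}\OO$, and it vanishes there when $v(d_1)>m$. So $J_{>l}$ acts trivially on the curve if $m\le l$, and the quotient is rational if $m>l$. It also acts trivially on the curves of depth $0$. Now the arguments of Theorem \ref{anyK} and subsection \ref{cover} show that the skeleton of $\Sigma_l$ is $z^{-1}(\T^l)$, with vertex set $z^{-1}(S^l)$. The map $\Sigma_l\to\Omega$ is finite and Galois of degree $[J:J_{>l}]$, which gives the assertions on the normalization and on the widths.
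\end{proof}

\subsection{Intersection data}\label{data}
We evaluate the length element of Theorem \ref{anyK} for $K=K_n$. On $z^{-1}(\T_n)$ we have $K_n\subset G_\eta$.

On an edge of $\BT$, the group $G_\eta$ is an Iwahori subgroup, and $[G_\eta:K_n]=(q-1)q^{3n-2}$. A full edge thus has width $1/((q+1)q^{3n-2})$. The first edge of each half-line has this width. Each further edge multiplies the index by $q$, and we sum a geometric series.

A branch leaving a vertex of $\BT$ starts with index $q^{3n-3}$. Between the special points of depths $j$ and $j+1$, the two conditions of Proposition \ref{stab} divide this index by $q^{2\lfloor j/2\rfloor}$ and by $q^j$. By (\ref{rhom}), $\rho$ increases there by $1/(q+1)$ for even $j$ and by $q/(q+1)$ for odd $j$.

A branch leaving a midpoint starts with index $q^{3n-2}$, and on it $\rho=\sigma$. For $j<4\sigma<j+1$, the two conditions divide the index by $q^{\lfloor j/2\rfloor}$ and by $q^{\lceil j/2\rceil}$.

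The results are collected in Table 1, which completes the proof of Theorem \ref{fiber}. The intersection multiplicity over $L$ is the width times the ramification index of $L/F$. For $n=2$ and odd $q$, we recover the widths in \cite[Table 1]{T1}.

\begin{center}
\renewcommand{\arraystretch}{2.2}
\begin{tabular}{|l|c|}\hline
Edge&Width\\\hline
to an Igusa component&$\dfrac1{(q^2-1)q^{3n-3}}$\\\hline
in $\BT$, from a vertex to a midpoint&$\dfrac1{2(q+1)q^{3n-2}}$\\\hline
between special points of integral depths $j$ and $j+1$&$\dfrac{q^{2j}}{(q+1)q^{3n-3}}$\\\hline
on a branch over a midpoint, from $\sigma=\sigma'$ to $\sigma=\sigma''>\sigma'$&$\dfrac{(\sigma''-\sigma')\,q^{\lfloor4\sigma'\rfloor}}{q^{3n-2}}$\\\hline
\end{tabular}

\medskip
Table 1: Widths in the stable model of $\X(\pi^n)$
\end{center}

\begin{thebibliography}{BCD}
\bibitem[BCD]{BCD} D. Banerjee, C. Chaudhuri and D. Das, {\it Semistable models of $X_0(p^r)$ over number fields}, arXiv:2612.40692.
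\bibitem[CM]{CM} R. Coleman and K. McMurdy, {\it Stable reduction of $X_0(p^3)$}, Algebra Number Theory 4 (2010).
\bibitem[Du]{Du} A. Ducros, {\it La structure des courbes analytiques}, book manuscript.
\bibitem[E]{E} B. Edixhoven, {\it Minimal resolution and stable reduction of $X_0(N)$}, Ann. Inst. Fourier 40 (1990), 31--67.
\bibitem[FGL]{FGL} L. Fargues, A. Genestier and V. Lafforgue, {\it L'isomorphisme entre les tours de Lubin--Tate et de Drinfeld}, Progr. Math. 262, 2008.
\bibitem[FS]{FS} L. Fargues and P. Scholze, {\it Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[GH]{GH} B. Gross and M. Hopkins, {\it Equivariant vector bundles on the Lubin--Tate moduli space}, Contemp. Math. 158 (1994).
\bibitem[H]{H} P. A. Helminck, {\it Toric ranks and component groups of modular curves}, arXiv:2403.09995.
\bibitem[IT]{IT} N. Imai and T. Tsushima, {\it Stable models of Lubin--Tate curves with level three}, arXiv:1111.1893.
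\bibitem[JL]{JL} C. Johansson and J. Ludwig, with an appendix by D. Hansen, {\it A quotient of the Lubin--Tate tower II}, arXiv:1812.08203.
\bibitem[PS]{PS} V. Pilloni and B. Stroh, {\it Cohomologie coh\'erente et repr\'esentations galoisiennes}, Ann. Math. Qu\'ebec 40 (2016).
\bibitem[SW]{SW} P. Scholze and J. Weinstein, {\it Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013).
\bibitem[Ta]{Ta} J. Tate, {\it $p$-divisible groups}, in Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967.
\bibitem[Te]{Te} M. Temkin, {\it Torsion-stabilized modular curves of level $p$}, arXiv:2607.08564.
\bibitem[T1]{T1} T. Tsushima, {\it Elementary computation of the stable reduction of the Drinfeld modular curve $X(\pi^2)$}, arXiv:1109.4381.
\bibitem[T2]{T2} T. Tsushima, {\it On non-abelian Lubin--Tate theory for ${\rm GL}(2)$ in the odd equal characteristic case}, arXiv:1604.08857.
\bibitem[W]{W} J. Weinstein, {\it Semistable models for modular curves of arbitrary level}, Invent. Math. 205 (2016), 459--526.
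\end{thebibliography}
\end{document}
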